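# Widder theory for the porous medium equation on manifolds, and the classification of all nonnegative solutions on hyperbolic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the initial data of nonnegative solutions of $u_t=\Delta u^m$, $m>1$, on every noncompact Riemannian manifold. We also characterize the manifolds on which these data determine the solution. When $\mathrm{Ric}\ge0$, this yields the analogues of the theorems of Aronson–Caffarelli, Bénilan–Crandall–Pierre and Dahlberg–Kenig. On hyperbolic space, where uniqueness fails, we find the explicit optimal class of initial data, and we classify all nonnegative solutions by their initial trace and a σ-finite trace at infinity.

## 1. Introduction

Let $M$ be a connected noncompact Riemannian manifold without boundary, of dimension $N\ge2$. Fix $o\in M$ and put $r=d(o,\cdot)$ and $B_R=B_R(o)$. Set
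$$q=\frac1m,\qquad p=\frac m{m-1},\qquad\text{so that } p(1-q)=1,\quad pq=p-1 .$$
A *solution* is a continuous nonnegative distributional solution of $u_t=\Delta u^m$ on $M\times(0,T)$. No growth condition is imposed. It has *initial trace* $\mu$, a Radon measure, if $u(t)\to\mu$ vaguely as $t\to0$. We always write
$$w(t)=\int_0^tu^m(\cdot,s)\,ds .$$

### Known results

In $\mathbb R^N$ the theory is complete. Every solution has an initial trace, with $\mu(B_R)=O(R^{N+2/(m-1)})$ [AC]. Every such measure occurs [BCP], and it determines the solution [DK1]. This "Widder theory" was recently extended to weighted equations on $\mathbb R^N$ [GMPS].

On manifolds, the best results I know are the following.

- On Cartan–Hadamard manifolds, Grillo, Muratori and Punzo treat finite measures [GMP1] and data with a sharp pointwise radial bound [GMP2, GMP3]. Uniqueness is proved within restricted classes. In [GMP3] it needs geometric hypotheses beyond those used for existence.
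- On nonparabolic manifolds with $\mathrm{Ric}\ge0$, solutions exist for data integrable against the Green function [GMoP, CGM].
- *Bounded* solutions are unique if and only if $M$ is stochastically complete [GIMP].
- On $\mathbb H^N$, Vázquez [V2] found an explicit nonzero solution with zero initial trace.

### Arbitrary manifolds

Let $\lambda>0$. A *$\lambda$-supersolution for $\mu$* is a function $0\le V\in L^1_{loc}$ with
$$-\Delta V+\lambda V^q\ge\mu$$
in distributions. If $\mu$ is not mentioned, it is $0$. A *$\lambda$-subsolution* is a continuous $v\ge0$ with $\Delta v\ge\lambda v^q$. Multiplication by $A>0$ changes $(\lambda,\mu)$ into $(A^{1-q}\lambda,A\mu)$.

Let $\lambda(\mu)\in[0,\infty]$ be the infimum of the $\lambda$ for which $\mu$ has a $\lambda$-supersolution. Let $T(\mu)$ be the supremum of the existence times of solutions with trace $\mu$, and $0$ if there are none. Put $T_\lambda=1/((m-1)\lambda^m)$.

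**Theorem 1.**

(a) If $M$ is stochastically complete, every solution has an initial trace.

(b) On every $M$,
$$\tfrac1{m-1}\,\lambda(\mu)^{-m}\le T(\mu)\le p^m\lambda(\mu)^{-m},$$
and a solution with trace $\mu$ exists on all of $(0,T_{\lambda(\mu)})$.

(c) On every $M$, the following are equivalent.

1. Two different solutions on a common time interval have the same initial trace.
2. Every $\mu$ with $\lambda(\mu)<\infty$ is the trace of two such solutions.
3. The equation $\Delta U=U^q$ has nonnegative $C^2$ solutions $U_1\not\equiv0$ and $U_2$ with $2U_1\le U_2$.

**Theorem 2.** Let $M$ be complete with $\mathrm{Ric}\ge0$. Every solution has an initial trace and is determined by it. A measure $\mu$ is an initial trace if and only if
$$\ell(\mu):=\limsup_{R\to\infty}\frac{\mu(B_R)}{R^{2/(m-1)}\operatorname{Vol}(B_R)}<\infty .$$
Moreover $T(\mu)\asymp\ell(\mu)^{1-m}$, with constants depending only on $N,m$.

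### Hyperbolic space: initial data

Use the ball model centred at $o$, with boundary sphere $\mathbb S$. Put $n=N-1$, and let $\gamma_\xi$ be the unit speed ray from $o$ to $\xi\in\mathbb S$.

Let $\mathcal D_0=\{\mathbb S\}$. For $j\ge1$, cut each face of $[-1,1]^N$ into $2^{nj}$ equal cubes and project radially. This gives nested partitions $\mathcal D_j$ of $\mathbb S$. For $Q\in\mathcal D_j$ put $|Q|=1/\#\mathcal D_j$ and
$$W_Q=\{\gamma_\xi(s):\ \xi\in Q,\ j\log2\le s<(j+1)\log2\}.$$

**Theorem 3.** A measure $\mu$ on $\mathbb H^N$ is an initial trace if and only if, for some $\lambda>0$, there are numbers $y_Q\in[0,\infty)$ with
$$y_Q+\lambda y_Q^q\ \ge\ \mu(W_Q)+\sum_{Q'\text{ child of }Q}\frac{|Q'|}{|Q|}\,y_{Q'}\qquad\text{for all }Q.\tag{1}$$
The infimum of these $\lambda$ is comparable to $\lambda(\mu)$, with constants depending only on $N,m$.

For radial $\mu$, condition (1) reduces to $\int_{B_R}e^{-nr}d\mu=O(R^p)$. For general $\mu$, solvability cannot be decided from the masses $\mu(B_R)$. Both facts are shown in §5.

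### Hyperbolic space: all solutions

Let $P(x,\xi)=\big((1-|x|^2)/|x-\xi|^2\big)^n$. For a finite measure $\sigma$ on $\mathbb S$ put $P\sigma=\int P(\cdot,\xi)\,d\sigma$. A *potential* is a nonnegative superharmonic function whose greatest harmonic minorant is $0$. For $f\ge0$ write
$$f\succeq\sigma\quad\text{if}\quad f\ge P\sigma-\pi\ \text{ a.e., for some potential }\pi .$$
Call a finite measure $\sigma$ *concentrated* if
$$\int_0^1\Big(\frac{\rho^n}{\sigma(B(\xi,\rho))}\Big)^{1-1/m}\frac{d\rho}\rho<\infty\qquad\text{for $\sigma$-a.e. }\xi.\tag{2}$$
Such measures are singular. They include all measures of upper local dimension less than $n$. A σ-finite measure is called concentrated if every finite measure below it is. Define
$$\operatorname{tr}f=\sup\{\sigma:\ \sigma\text{ finite and concentrated},\ f\succeq\sigma\}.$$

A *boundary datum* is a measure $\nu$ on $\mathbb S\times[0,T)$ such that $\nu_t=\nu(\,\cdot\times[0,t))$ is σ-finite and concentrated for every $t<T$. Let $\lambda(\mu,\sigma)$ be the infimum of the $\lambda$ for which $\mu$ has a $\lambda$-supersolution $V$ with $\operatorname{tr}V\ge\sigma$. For finite concentrated $\sigma$ this equals $\lambda(\mu)$, because one may add $P\sigma$ to $V$.

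**Theorem 4.** Let $M=\mathbb H^N$ and $0<T\le\infty$.

(a) Every solution on $(0,T)$ has an initial trace $\mu$. The formula $\nu_t=\sup_{s<t}\operatorname{tr}w(s)$ defines a boundary datum $\nu$, and $\lambda(\mu,\nu_t)\le p(T-t)^{-q}$ for $t<T$.

(b) Two solutions with the same pair $(\mu,\nu)$ coincide.

(c) If $\nu$ is a boundary datum and $\lambda(\mu,\nu_t)\le((m-1)T)^{-q}$ for all $t<T$, then $(\mu,\nu)$ comes from a solution on $(0,T)$.

In particular, global solutions correspond bijectively to pairs $(\mu,\nu)$ with $\lambda(\mu,\nu_t)=0$ for all $t$. Vázquez's solution corresponds to $\mu=0$ and a single atom of $\nu$ at time $0$. Finite boundary measures do not suffice: there are solutions on $\mathbb H^2$ whose trace is infinite on every arc (§6). For infinite boundary measures, the growth condition is given only in the elliptic form above.

Finally, §7 removes the extra geometric hypotheses from the uniqueness results of [GMP3] in its existence class, for solutions of any sign.

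**Method.** Using potentials with a time shift goes back to Pierre [Pi]. Exhausting solutions by ones with harmonic majorants is an idea from the theory of $\Delta u=u^\alpha$, $\alpha>1$ [Dy]. Boundary measures for the porous medium equation on bounded domains appear in [DK2]. The main new steps are Lemma 8, which turns any failure of uniqueness into elliptic subsolutions with arbitrarily large parameter, and Lemma 13, which extracts a boundary measure from them.

## 2. Local tools

We use the following standard local theory [DaK, DGV, V1].

**(L1)** On a smooth precompact domain, the Dirichlet problem with continuous nonnegative data on the parabolic boundary has a solution continuous up to that boundary. Such solutions obey the comparison principle.

**(L2)** Solutions satisfy interior Hölder estimates. In particular, locally bounded families are locally equicontinuous. By scaling, for each compact $K$ there are $c,\rho_0>0$ with the following property. If $x\in K$, $\rho\le\rho_0$, $u(x,t)=a>0$ and $u\le2a$ on $B_\rho(x)\times(t-a^{1-m}\rho^2,t]$, then $u(\cdot,t)\ge a/2$ on $B_{c\rho}(x)$.

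We also use Kato's inequality: if $f,F\in L^1_{loc}$ and $\Delta f\ge F$, then $\Delta f_+\ge F1_{\{f>0\}}$. It gives:

**(K)** If $v$ is a $\lambda$-subsolution and $V$ a $\lambda$-supersolution, then $(v-V)_+$ is subharmonic.

Say that a family of solutions has *locally bounded mass* if $\int_Ku(t)$ is uniformly bounded for $0<t\le S$, for every compact $K$ and every $S<T$.

**Lemma 5.** A solution with locally bounded mass has an initial trace $\mu$. Moreover $w(t)\to0$ in $L^1_{loc}$ as $t\to0$, and
$$\Delta w(t)=u(t)-\mu.\tag{3}$$
Let $u_j$ be solutions on domains exhausting $M$, with traces $\mu_j\to\mu$ and locally bounded mass. Then a subsequence converges locally uniformly to a solution with trace $\mu$, and $w_j(t)\to w(t)$ in $L^1_{loc}$. The mass hypothesis holds if $w_j(t)$ is bounded in $L^1_{loc}$ for each $t$.

*Proof.* Let $1/\alpha=m-1+2/N$. We claim that $u\le C(1+t^{-\alpha})$ on $K\times(0,S]$, where $C$ depends on $u$ only through a mass bound $A$ on a neighbourhood of $K$.

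At a point where $u=a$ is large, apply (L2) with $\rho=La^{-1/N}$. If $u\le2a$ on the cylinder, the mass is at least $c'L^N$. Fix $L$ with $c'L^N>A$. Then the cylinder, whose height is $L^2a^{-1/\alpha}$, contains a point where $u>2a$.

Start at a point of $K$ where $u\ge C(1+t^{-\alpha})$ and iterate. The radii and heights decrease geometrically. For large $C$ the points stay in a compact set on which $u$ is continuous, while the values tend to infinity. This contradiction proves the claim.

It follows that $\int_Ku^m(t)\le C(1+t^{-\alpha(m-1)})$, and $\alpha(m-1)<1$. The assertions now follow from the equation, (L2) and dominated convergence. The last one follows from (3). ∎

**Lemma 6.** Let $u\ge\tilde u$ be solutions on an open set, with traces $\mu,\tilde\mu$, and let $0\le s<S<T$. There is a $p(S-s)^{-q}$-supersolution $V$ for $\mu-\tilde\mu$ with
$$(w-\tilde w)(s)\le V\le(w-\tilde w)(S).$$
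It is continuous up to the boundary if $u,\tilde u$ are continuous up to the parabolic boundary.

*Proof.* Let $\phi(t)=((S-t)/(S-s))^p$, so that $|\phi'|=p\phi^q/(S-s)$. Put $V=\int_s^S|\phi'|(w-\tilde w)\,dt$. Integration by parts gives $V\ge\int_s^S\phi\,(u^m-\tilde u^m)\,dt$. By (3), the inequality $u-\tilde u\le(u^m-\tilde u^m)^q$ and Jensen's inequality,
$$\Delta V+\mu-\tilde\mu\le\frac p{S-s}\int_s^S\big(\phi\,(u^m-\tilde u^m)\big)^qdt\le p(S-s)^{-q}V^q.\qquad∎$$

**Lemma 7.** Let $\Omega$ be precompact, and let $u$ be a solution continuous on $\bar\Omega\times[0,S]$, where $S<T_\lambda$. Let $V\in C^2(\bar\Omega)$ be a $\lambda$-supersolution for $u(0)$, and let $0\le h\in C(\bar\Omega)$ be harmonic. If $w(S)\le V+h$ on $\partial\Omega$, then
$$w(t)\le\chi(t)V+h\quad(t\le S),\qquad\text{where }\chi(t)=(1-t/T_\lambda)^{-1/(m-1)} .$$

*Proof.* We have $\chi\ge1$ and $\chi'=(\lambda\chi)^m$. Suppose $F=w-\chi V-h-\epsilon t$ has a positive maximum. It is attained with $x\in\Omega$ and $t>0$. There $F_t\ge0$, so $u>\lambda\chi V^q$. But $\Delta F$ is continuous, and
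$$\Delta F=u-u(0)-\chi\Delta V\ge u-\lambda\chi V^q>0$$
at that point. This is impossible at a maximum. Let $\epsilon\to0$. ∎

**Lemma 8.** Let $u_1\ne u_2$ be solutions on $M\times(0,T)$ with the same initial trace. After possibly exchanging them, there are $0<t_1<t_2<T$ such that, **for every** $\Lambda>0$, some $\Lambda$-subsolution $v\not\equiv0$ satisfies
$$v\le\big(w_1(t_1)-w_2(t_2)\big)_+ .$$

*Proof.* Put $D(x,s,t)=w_1(x,s)-w_2(x,t)$ for $s,t\in(0,T)$. By (3), $\Delta D=u_1(s)-u_2(t)$. So $D$ has a jointly continuous version, which is $C^1$ in $(s,t)$.

For fixed $\delta>0$ we have $\Delta D(\cdot,s,\delta)\ge-u_2(\delta)$, and $D(\cdot,s,\delta)_+\le w_1(s)\to0$ in $L^1_{loc}$ as $s\to0$. The local maximum estimate gives
$$D(\cdot,s,\delta)_+\to0\quad\text{locally uniformly as }s\to0.\tag{4}$$

We may assume that $D(x_*,t_*,t_*)>0$ at some point. Choose $\delta>0$ so small that
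$$E(x,t)=D\big(x,t,(1+\delta)t+\delta\big)$$
is defined for $0<t\le t_*$ and $E(x_*,t_*)>0$. By (4), $E_+$ extends continuously by $0$ to $t=0$. The elementary inequality $a^m-(1+\delta)b^m\le C_\delta(a-b)_+^m$ gives
$$E_t\le C_\delta(\Delta E)_+^m.\tag{5}$$

Let $t_0\in[0,t_*)$ be the last time in $[0,t_*]$ at which $E_+\equiv0$. For small $\tau\le\delta/2$ define
$$v(x)=\max_{t_0\le t\le t_0+\tau}e^{-(t-t_0)/\tau}E_+(x,t).$$
Then $v$ is continuous and nonzero. It obeys the required bound with $t_1=t_0+\delta/2$ and $t_2=t_0+\delta$.

If $v(x)>0$, the maximum is attained at some $t>t_0$, and there $E_t\ge E/\tau$. The function $\varphi=e^{-(t-t_0)/\tau}E(\cdot,t)$ touches $v$ from below at $x$ and has continuous Laplacian. By (5),
$$\Delta\varphi(x)\ge\Lambda_\tau v(x)^q,\qquad\Lambda_\tau=e^{-1}(C_\delta\tau)^{-q}.$$
If $v(x)=0$, the function $\varphi=0$ has the same properties.

Let $f$ be any local solution of $\Delta f=\Lambda_\tau v^q-\epsilon$. The functions $\varphi$ show that $v-f-h$ has no local maximum for any harmonic $h$. So $v-f$ is subharmonic. Hence $\Delta v\ge\Lambda_\tau v^q$ in distributions, and $\Lambda_\tau\to\infty$ as $\tau\to0$. ∎

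## 3. Proof of Theorem 1

Fix an exhaustion by smooth domains $\Omega_j\Subset\Omega_{j+1}$.

**(a)** By Lemma 5 it suffices to bound the mass. Suppose that $A_j=\int\zeta u(t_j)\to\infty$, where $t_j\to0$ and $\zeta\in C_c(M;[0,1])$. Let $y_j$ solve the equation in $\Omega_j$ with initial datum $\zeta u(t_j)/A_j$ and zero boundary values. Its mass is at most $1$. So a subsequence converges to a nonzero solution $y$ on $M\times(0,\infty)$.

By comparison, $Ay_j(A^{m-1}t)$ is nondecreasing in $A$, and is at most $u(t_j+t)$ for $A\le A_j$. Hence $Ay(A^{m-1}t)$ increases, as $A\to\infty$, to a nonzero solution of the form $t^{-1/(m-1)}F(x)$ lying below $u$.

Thus $-\Delta F^m=F/(m-1)$, so $F$ is positive and smooth. By concavity of $s\mapsto s^{1-q}$ we get $\Delta F^{m-1}\le-1/m$. This gives $\int_0^\infty e^{t\Delta}1\,dt\le mF^{m-1}<\infty$, contradicting stochastic completeness.

**(b)** The upper bound is Lemma 6 with $\tilde u=0$ and $s=0$.

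For the lower bound, let $V$ be a $\lambda$-supersolution for $\mu$. Let $e^{t\Delta_\Omega}$ be the Dirichlet heat semigroup of a smooth precompact domain. Then
$$-\Delta e^{t\Delta_\Omega}V+\lambda\big(e^{t\Delta_\Omega}V\big)^q\ge e^{t\Delta_\Omega}\mu\quad\text{in }\Omega.\tag{6}$$
Indeed, on $\Omega$ the function $V$ is the Green potential of the finite signed measure $-\Delta V$ plus a harmonic function $h\ge0$. The function $e^{t\Delta_\Omega}h$ is superharmonic. Jensen's inequality now gives (6).

Take $\zeta_j\in C_c(\Omega_j;[0,1])$ equal to $1$ on $\Omega_{j-1}$, and put
$$f_j=\zeta_je^{\epsilon_j\Delta_{\Omega_{j+1}}}\mu,\qquad V_j=e^{\epsilon_j\Delta_{\Omega_{j+1}}}V.$$
Choose $\epsilon_j$ so small that $f_j\to\mu$ vaguely and $V_j\to V$ in $L^1_{loc}$. This can be arranged simultaneously for a sequence of supersolutions whose parameters tend to $\lambda(\mu)$.

Let $\tilde u_j$ solve the equation in $\Omega_j$ with initial datum $f_j$ and zero boundary values. Lemma 7 gives $\tilde w_j(t)\le\chi(t)V_j$ for $t<T_\lambda$. Lemma 5 produces the required solution.

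**(c)** Clearly 2 implies 1. Put $b=2^{1-q}>1$.

*1 implies 3.* Lemmas 6 and 8 give, after scaling, a $1$-supersolution $V$ and a nonzero $b$-subsolution $v\le V$. For $c\in\{1,b\}$ solve $\Delta U_j^c=c(U_j^c)^q$ in $\Omega_j$ with boundary values $v$. By (K), these functions increase with $j$ and $v\le U_j^b\le U_j^1\le V$. They are subharmonic, hence locally bounded, so they converge to $C^2$ solutions $U^c$. Take $U_1=U^b/2$ and $U_2=U^1$.

*3 implies 2.* The function $v=2U_1$ is a $b$-subsolution below $U=U_2$. Multiplying it by a constant at least $1$, we may assume $\sup_{\{v>0\}}v/U=1$. For $0<\epsilon<1$,
$$v_\epsilon=\epsilon^{-1}\big(v-(1-\epsilon)U\big)_+$$
is nonzero and at most $v$. Where it is positive, $(1-\epsilon)U^q\le v^q$. So $v_\epsilon$ is a $(b-1)/\epsilon$-subsolution.

Keep the notation of (b), and let $T=T_{\lambda+1}$. Choose $0\le\vartheta\in C_c((0,T/3))$ with integral $1$. Let $u_j\ge\tilde u_j$ have initial datum $f_j$ and boundary values $u_j^m=\vartheta(t)U$. Lemma 7 applies with the $(\lambda+1)$-supersolution $V_j+U$. So along a subsequence $u_j\to u$ and $\tilde u_j\to\tilde u$, and both limits have trace $\mu$.

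Lemma 6 with $s=T/3$ and $S=2T/3$ gives a supersolution in $\Omega_j$ which equals $U$ on $\partial\Omega_j$. Its parameter does not depend on $j$. By (K) it dominates $v_\epsilon$ for a fixed small $\epsilon$. Hence $(w-\tilde w)(2T/3)\ge v_\epsilon$, and $u\ne\tilde u$. ∎

## 4. Proof of Theorem 2

When $\mathrm{Ric}\ge0$, the manifold is stochastically complete, volume is doubling, and $\Delta r^2\le2N$. We also use three classical facts, with constants depending only on $N$.

- The heat kernel has two-sided Gaussian bounds, and its gradient has the Gaussian upper bound with an extra factor $t^{-1/2}$ [LY].
- Nonnegative subharmonic functions satisfy $\sup_{B_R}v\le C\operatorname{Vol}(B_{2R})^{-1}\int_{B_{2R}}v$ [LS].
- There are cutoffs, equal to $1$ on $B_R$ and supported in $B_{2R}$, with $R|\nabla\zeta|+R^2|\Delta\zeta|\le C$ [CC].

**Necessity.** Let $V$ be a $\lambda$-supersolution for $\mu$. By (6), the function $Y(t)=e^{t\Delta_\Omega}V+\int_\epsilon^te^{s\Delta_\Omega}\mu\,ds$ satisfies $Y'\le\lambda Y^q$ for $t\ge\epsilon$. Integrate, let $\epsilon\to0$, and let $\Omega\uparrow M$. This gives
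$$e^{t\Delta}V+\int_0^te^{s\Delta}\mu\,ds\le\big(V^{1/p}+\lambda t/p\big)^p\quad\text{a.e.}$$
Evaluate at one point with $t=2R^2$. The lower Gaussian bound yields, for large $R$,
$$\int_{B_R}V+R^2\mu(B_R)\le C\lambda^pR^{2p}\operatorname{Vol}(B_R).\tag{7}$$
Since $2p-2=2/(m-1)$, we get $\ell(\mu)\le C\lambda(\mu)^p$.

**Sufficiency.** Let $a>\ell(\mu)$. Choose $R_0$ with $\mu(B_R)\le aR^{2p-2}\operatorname{Vol}(B_R)$ for $R\ge R_0$. For $R=2^jR_0$ with $j\ge1$, let $\mu_R$ be the restriction of $\mu$ to $B_R\setminus B_{R/2}$. Let $\zeta_R$ be a cutoff equal to $1$ on $B_{2R}\setminus B_{R/4}$ and supported in $B_{4R}\setminus B_{R/8}$. For $j=0$ make the same definitions without removing the inner balls.

Put $U_R=\int_0^{R^2}e^{t\Delta}\mu_R\,dt$, so that $-\Delta U_R=\mu_R-e^{R^2\Delta}\mu_R$. The upper Gaussian bounds give $e^{R^2\Delta}\mu_R\le CaR^{2p-2}$ on $B_{4R}$. They also give $U_R+R|\nabla U_R|\le CaR^{2p}$ on the support of $\nabla\zeta_R$. Hence
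$$-\Delta(\zeta_RU_R)\ge\mu_R-CaR^{2p-2}1_{\operatorname{supp}\zeta_R}.$$
The function $V=\sum_R\zeta_RU_R+a(R_0^2+r^2)^p$ therefore satisfies
$$-\Delta V\ge\mu-Ca(R_0^2+r^2)^{p-1}\ge\mu-Ca^{1/p}V^q.$$
Thus $\lambda(\mu)^p\asymp\ell(\mu)$, and Theorem 1(b) applies.

**Uniqueness.** If uniqueness fails, Lemmas 6 and 8 give nonzero $\Lambda$-subsolutions $v\le V$ for every $\Lambda$, with $V$ a fixed supersolution. By (7) and the mean value inequality, $v\le C_0(1+r)^{2p}$, with $C_0$ independent of $\Lambda$.

For any $x$, the function $2C_0d(x,\cdot)^{2p}$ is a $C_1$-supersolution, where $C_1=C_1(C_0,N,m)$. It exceeds $v$ near infinity. If $\Lambda\ge C_1$, then (K) gives $v(x)=0$. Since $x$ is arbitrary, this is a contradiction. ∎

## 5. Initial data on hyperbolic space

In §§5–6, $M=\mathbb H^N$. Let $\eta_j\ge0$ be a smooth radial kernel of integral $1$, supported in a ball of radius $1/j$. Convolution with $\eta_j$ commutes with $\Delta$ and fixes harmonic functions. By Jensen's inequality it turns $\lambda$-supersolutions for $\mu$ into $\lambda$-supersolutions for $\mu*\eta_j$.

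The Green function is $G(x,y)=g(d(x,y))$, with $g(d)\asymp e^{-nd}$ for $d\ge1$. For smooth $0\le k\le1$, let $G_k$ be the Green function of $-\Delta+k$. Put $R_k=G_k/G\le1$, with $R_k=1$ on the diagonal. By Harnack's inequality and local Green function bounds, $R_k$ changes by a bounded factor when either variable moves a bounded distance.

Since $-\Delta$ has a spectral gap, these operators are uniformly weakly coercive, and the following theorem applies.

**Ancona's theorem** [An1; see also An2, KL]. Uniformly in $0\le k\le1$,
$$R_k(x,y)\asymp R_k(x,z)R_k(z,y)\qquad\text{for }z\in[x,y].\tag{8}$$
The limits $K_\xi=\lim_{y\to\xi}G_k(\cdot,y)/G_k(o,y)$ exist for $\xi\in\mathbb S$. Every positive solution of $\Delta f=kf$ equals $\int K_\xi\,d\omega(\xi)$ for a finite measure $\omega$ on $\mathbb S$.

In particular,
$$G_k(x,z)G_k(z,y)\ge c\,G_k(x,y)\quad\text{if }d(x,y)\ge5\text{ and }d(z,[x,y])\le1.\tag{9}$$

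Put $\beta=n(1-q/2)<n$. Call a smooth $k>0$ *tame* if $k(x)\le C_0e^{\beta d(x,y)}k(y)$ for all $x,y$. Constants below may depend on $C_0$.

**Lemma 9.** If $k$ is tame and $d(x,y)\ge5$, then
$$\int\frac{G(x,z)G(z,y)}{G(x,y)}\,k(z)\,dz\le C\int_{[x,y]}k.\tag{10}$$
If also $k\le1$, then for all $x,y$,
$$c\exp\Big(-C\int_{[x,y]}k\Big)\le R_k(x,y)\le C\exp\Big(-c\int_{[x,y]}k\Big).\tag{11}$$

*Proof.* Take equally spaced points $x_i$ on $[x,y]$, including the endpoints, with spacing between $1$ and $2$. Hyperbolicity gives
$$d(x,z)+d(z,y)\ge d(x,y)+2d(z,[x,y])-C.$$
So the quotient in (10) is at most $C\sum_i g(d_i)e^{-nd_i}$, where $d_i=d(z,x_i)$. Since $g(d)e^{(\beta-n)d}$ is integrable over $\mathbb H^N$, the integral is at most $C\sum_ik(x_i)$. This proves (10).

For (11) we may assume $d(x,y)\ge5$. By the Feynman–Kac formula and Hölder's inequality, $f(\theta)=\log G_{\theta k}(x,y)$ is convex on $[0,1]$. The resolvent identity gives
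$$-f'(\theta)=\int\frac{G_{\theta k}(x,z)G_{\theta k}(z,y)}{G_{\theta k}(x,y)}\,k(z)\,dz .$$
By (9), convexity and (10),
$$c\int_{[x,y]}k\le-f'(\theta)\le-f'(0)\le C\int_{[x,y]}k .$$
Integrate in $\theta$. ∎

**Lemma 10.** Let $V\ge1$ be a smooth $1$-supersolution with $V(y)\le C_1\int_{B_4(y)}V$ for all $y$. Then
$$V(y)\le C(1+d)^pe^{nd}\,V(x),\qquad d=d(x,y).$$
In particular $V^{q-1}$ is tame. The constants depend only on $N,m,C_1$. The hypotheses hold for $V=1+V_0*\eta_1$ whenever $V_0$ is a $1$-supersolution.

*Proof.* Let $\bar V(s)$ be the spherical mean about $x$, and let $Y(s)=\max_{[0,s]}\bar V$. From $(\sinh^n s\,\bar V')'\le\sinh^n s\,\bar V^q$ we get $\bar V'\le Y^q$. So $Y(s)\le V(x)+sY(s)^q$, whence $Y(s)\le2V(x)+(2s)^p$. Now use $V(y)\le C_1\operatorname{Vol}(B_{d+4})\,Y(d+4)$.

The last assertion follows from $V_0*\eta_1(y)\le C\int_{B_1(y)}V_0\le C\int_{B_2(y)}V_0*\eta_1$. ∎

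**Proof of Theorem 3.** The sets $W_Q$ partition $\mathbb H^N$. They have bounded diameter and volume comparable to $1$. Choose $x_Q\in W_Q$ and write $k_Q=k(x_Q)$.

For $Q'\subseteq Q$ we have $e^{-nd(x_Q,x_{Q'})}\asymp|Q'|/|Q|$. The ray from $o$ to $x_{Q'}$ crosses $W_{Q''}$ for every ancestor $Q''$ of $Q'$. So for tame $k\le1$, (11) gives
$$c\prod(1+C_2k_{Q''})^{-1}\le R_k(x_Q,x_{Q'})\le C\prod(1+c_2k_{Q''})^{-1},\tag{12}$$
with products over $Q'\subseteq Q''\subsetneq Q$.

Both infima in the theorem are homogeneous of degree $1-q$ in $\mu$. By Theorem 1(b), it therefore suffices to prove the following two implications, with constants depending only on $N,m$.

*A $1$-supersolution $V_0$ for $\mu$ gives (1) with $\lambda=C$.* Let $V=1+V_0*\eta_1$ and $k=V^{q-1}$. Then $(-\Delta+k)V\ge\mu*\eta_1$, so $V\ge G_k(\mu*\eta_1)$. Put
$$y_Q=\sum_{Q'\subseteq Q}\frac{|Q'|}{|Q|}\,\mu(W_{Q'})\prod_{Q'\subseteq Q''\subseteq Q}(1+C_2k_{Q''})^{-1}.$$
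By (12), $y_Q\le CV(x_Q)$, and hence $k_Qy_Q\le Cy_Q^q$. The right side of (1) equals $(1+C_2k_Q)y_Q$. So (1) holds.

*If (1) holds with a small $\lambda=\epsilon(N,m)$, then $\mu$ has a $1$-supersolution.* Let $\mu_J$ be the restriction of $\mu$ to the generations $j\le J$, and set $y_Q=0$ in later generations. Then (1) holds for $\mu_J$. With $f=\mu_J*\eta_1$, solve
$$-\Delta U+U(1+U)^{q-1}=f,\qquad0\le U\le Gf .$$
Then $V=1+U$ is a $1$-supersolution for $f$. Testing with a cutoff gives
$$\sup_{B_1(y)}f\le C\int_{B_3(y)}f\le C\int_{B_4(y)}V.$$
Since $-\Delta V\le f$, the local maximum estimate shows that Lemma 10 applies with universal constants. So $k=V^{q-1}/2$ is tame. Since $U$ vanishes at infinity,
$$U+G_k(kU)=G_kf.\tag{13}$$

Define
$$a_Q=\min_{Q^*\supseteq Q}R_k(o,x_{Q^*})\prod_{Q\subseteq Q''\subsetneq Q^*}(1+c_2k_{Q''})^{-1}.$$
By (8) and (12), $a_Q\asymp R_k(o,x_Q)$. If $\hat Q$ is the parent of $Q$, then $a_{\hat Q}\ge(1+c_2k_Q)a_Q$. Multiply (1) by $|Q|a_Q$, sum, and use Young's inequality:
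$$\begin{aligned}\sum_Q|Q|a_Q\,\mu_J(W_Q)&\le y_{\mathbb S}+y_{\mathbb S}^q+\sum_{Q\ne\mathbb S}|Q|a_Q\big(\epsilon y_Q^q-c_2k_Qy_Q\big)\\&\le y_{\mathbb S}+y_{\mathbb S}^q+C\epsilon^p\sum_Q|Q|a_Qk_Q^{1-p}.\end{aligned}$$
The left side is at least $cG_kf(o)$. Also $k^{1-p}=Ck(1+U)$ and $G_kk\le1$. So (13) gives
$$U(o)+G_k(kU)(o)\le C(1+y_{\mathbb S})+C\epsilon^pG_k(kU)(o).$$
The last term is finite by (13), and for small $\epsilon$ it is absorbed.

By Lemma 10, the functions $V$ are locally bounded uniformly in $J$. They increase to a $1$-supersolution for $\mu*\eta_1$. The kernel $g-g*\eta_1$ is nonnegative and compactly supported. Adding $\mu*(g-g*\eta_1)$ gives a $1$-supersolution for $\mu$. ∎

**Consequences.** Let $b_j=\sum_{\mathcal D_j}|Q|\mu(W_Q)$. Averaging (1) shows that $Y_j=\sum_{\mathcal D_j}|Q|y_Q+\sum_{i<j}b_i$ satisfies $Y_{j+1}\le Y_j+\lambda Y_j^q$. So every initial trace satisfies
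$$\int_{B_R}e^{-nr}d\mu=O(R^p).\tag{14}$$
If $\mu$ is radial, then $\mu(W_Q)\le Cb_j$ for $Q\in\mathcal D_j$. In that case (14) is also sufficient: take $y_Q=A(j+1)^p-C\sum_{i<j}b_i$ with $A$ large.

Next put $z_Q=|Q|y_Q$. By (1), both $|Q|\mu(W_Q)$ and $z_{Q'}$, for any child $Q'$, are at most $z_Q+\lambda|Q|^{1-q}z_Q^q$. Since $\sum_j2^{-nj(1-q)}<\infty$, all these numbers are bounded. So every initial trace satisfies $\mu(B_1(x))=O(e^{nr(x)})$.

Thus if $r(x_j)=2^j$, the measure $\sum_jje^{nr(x_j)}\delta_{x_j}$ is not an initial trace, although its rotational average is one.

## 6. The trace at infinity

We use three properties of the relation $\succeq$.

**(T1)** $(P\sigma-P\sigma')_+\succeq(\sigma-\sigma')_+$. Consequently, $f\succeq\sigma$ and $f\succeq\sigma'$ imply $f\succeq\sigma\vee\sigma'$.

This is the Riesz decomposition, since $P((\sigma-\sigma')_+)$ is the least harmonic majorant of $(P\sigma-P\sigma')_+$.

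**(T2)** If $f\succeq\sigma_j$ and $\sigma_j\uparrow\sigma$ with $\sigma$ finite, then $f\succeq\sigma$.

Indeed, $P\sigma-f\le\inf_j(\pi_j+P(\sigma-\sigma_j))$ a.e. The lower regularization of this infimum is superharmonic and has no positive harmonic minorant.

**(T3)** If $v\le P\sigma$ is a $\lambda$-subsolution and $V\succeq\sigma$ is a $\lambda$-supersolution, then $v\le V$.

Indeed, $(v-V)_+$ is subharmonic and lies below a potential.

**Lemma 11.** Let $\lambda>0$. A finite measure $\sigma$ is concentrated if and only if there is a $\lambda$-subsolution $v_\sigma$ with $v_\sigma\le P\sigma$ and $v_\sigma\succeq\sigma$. The finite concentrated measures are closed under passing to smaller measures, multiples, and countable sums of finite total mass.

*Proof.* Let $\mathcal A_\lambda$ be the class of $\sigma$ for which $v_\sigma$ exists. If $\sigma'\le\sigma$, then $(v_\sigma-P(\sigma-\sigma'))_+$ serves for $\sigma'$. Sums of subsolutions are subsolutions, so by (T2) the class is closed under sums of finite total mass. Finally, $Av_\sigma$ serves for $A\sigma$ with parameter $A^{1-q}\lambda$. Hence $\mathcal A=\mathcal A_\lambda$ does not depend on $\lambda$, and it has the stated closure properties.

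Let $h=P\sigma\not\equiv0$. The formula for $P$ gives
$$h(\gamma_\xi(s))\ge ce^{ns}\sigma(B(\xi,e^{-s})),\qquad h(x)\le e^{nd(x,y)}h(y).\tag{15}$$

Suppose (2) holds. Then $h^{q-1}$ is tame, and $I(\xi)=\int_0^\infty h^{q-1}(\gamma_\xi(s))\,ds$ is finite $\sigma$-a.e. Let $\sigma'$ be the restriction of $\sigma$ to $\{I\le L\}$. Take $x=o$ in (10), let $y\to\xi$ along $\gamma_\xi$, and integrate against $\sigma'$. This shows that $\pi=G(h^{q-1}P\sigma')$ is finite. Put
$$v=(2P\sigma'-h-\pi)_+\le P\sigma'.$$
By (T1), $v\succeq\sigma'$. Where $v>0$ we have $\Delta v=h^{q-1}P\sigma'\ge h^q/2\ge v^q/2$. So $\sigma'\in\mathcal A$ for every $L$, and hence $\sigma\in\mathcal A$.

Conversely, let $v=v_\sigma$. Then $\pi=h-v$ is a potential, and $\lambda G(v^q)\le\pi$. By the Fatou–Naïm–Doob theorem [An2], $\pi/h$ has minimal fine limit $0$ at $\sigma$-a.e. $\xi$. A union of unit balls centred along $\gamma_\xi$ and tending to $\xi$ is not minimally thin there. Together with the weak Harnack inequality, this gives
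$$\int_{B_1(\gamma_\xi(s))}\pi=o\big(h(\gamma_\xi(s))\big)\qquad\text{for $\sigma$-a.e. }\xi .$$
Since $v^q\ge h^{q-1}v$, there is $c>0$ such that the sets
$$F_L=\Big\{\xi:\ \int_{B_1(\gamma_\xi(s))}v^q\ge c\,h(\gamma_\xi(s))^q\text{ for all }s\ge L\Big\}$$
increase to a set of full $\sigma$-measure.

For $s\ge L$ and $\rho=e^{-s}$, take a maximal $\rho/2$-separated set $\{\xi_i\}\subset F_L$. The balls $B_1(\gamma_{\xi_i}(s))$ have bounded overlap. By (15),
$$\begin{aligned}\int_{F_L}\Big(\frac{\rho^n}{\sigma(B(\xi,\rho))}\Big)^{1-q}d\sigma&\le\sum_i\rho^{n(1-q)}\sigma(B(\xi_i,\rho/2))^q\\&\le C\sum_i\rho^nh(\gamma_{\xi_i}(s))^q\le C\int_{\{|r-s|<1\}}G(o,\cdot)\,v^q .\end{aligned}$$
The last expression is integrable in $s$. This proves (2). ∎

**Lemma 12.** Let $0\le f\le V$ for some $\lambda$-supersolution $V$. Then $\operatorname{tr}f$ is σ-finite. A finite measure $\sigma$ satisfies $\sigma\le\operatorname{tr}f$ if and only if it is concentrated and $f\succeq\sigma$.

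*Proof.* Let $\mathcal F$ be the family defining $\operatorname{tr}f$. It is closed under $\vee$, under passing to smaller measures, and under increasing limits of finite mass.

For mutually singular $\sigma_1,\dots,\sigma_l\in\mathcal F$, (T3) gives $\sum v_{\sigma_i}\le V$. Integrating over balls, we see that every family of mutually singular nonzero members of $\mathcal F$ is countable. A maximal such family yields a finite measure $\omega$ with respect to which all members of $\mathcal F$ are absolutely continuous.

Hence $\operatorname{tr}f=\phi\,\omega$, where $\phi$ is the essential supremum of their densities. It is an increasing limit of such densities, which proves the second assertion.

Finally, let $\sigma=\omega|_{\{\phi=\infty\}}$. Then $l\sigma\in\mathcal F$ for all $l\in\mathbb N$, so $lv_\sigma\le V$ by (T3). Thus $\sigma=0$. ∎

**Lemma 13.** Let $v\not\equiv0$ be a $3\lambda$-subsolution lying below a $\lambda$-supersolution $V_0$. Then $v\succeq\sigma$ for some nonzero finite concentrated $\sigma$.

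*Proof.* By scaling, take $\lambda=1/2$. Let $V=1+V_0*\eta_1$. Since $v$ is subharmonic, $v\le V$. By Lemma 10, $k=V^{q-1}\le1$ is tame. As $kv\le v^q$,
$$(\Delta-k)v\ge\tfrac12v^q,\qquad(\Delta-k)V\le-\tfrac12kV.\tag{16}$$

So $v$ has a least $(\Delta-k)$-harmonic majorant $Z\le V$, and $G_k(kZ)\le G_k(kV)\le2V$. Write $Z=\int K_\xi\,d\omega$, and put $I(\xi)=\int_0^\infty k(\gamma_\xi(s))\,ds$. By (9), $G_k(o,\cdot)K_\xi\ge c$ within distance $1$ of $\gamma_\xi$. Therefore
$$\int I\,d\omega\le CG_k(kZ)(o)<\infty.$$

Choose $L$ so that $\omega'=\omega|_{\{I\le L\}}\ne0$. If $I(\xi)\le L$, then (11) gives $G_k(o,y)\ge c_LG(o,y)$ along $\gamma_\xi$. Hence $K_\xi\le c_L^{-1}P(\cdot,\xi)$, and
$$Z':=\int K_\xi\,d\omega'\le c_L^{-1}P\omega'.$$

Put $v'=(v-(Z-Z'))_+\le\min(v,Z')$. It is nonzero, since otherwise $Z-Z'$ would be a smaller majorant of $v$. By (16) and Kato's inequality, $v'$ is a $\frac12$-subsolution. It has a harmonic majorant; let $P\sigma$ be the least one. Then $\sigma\ne0$ and $v\ge v'\succeq\sigma$. By Lemma 11, $\sigma$ is concentrated. ∎

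**Proof of Theorem 4(a).** The initial trace exists by Theorem 1(a). For $t<S<T$, Lemma 6 gives a $p(S-t)^{-q}$-supersolution for $\mu$ above $w(t)$. This gives the bound on $\lambda(\mu,\nu_t)$. By Lemma 12, the measures $\nu_t$ are σ-finite and concentrated. They are nondecreasing and left-continuous in $t$, so they define a unique boundary datum.

**Proof of Theorem 4(b).** Suppose $u_1\ne u_2$. Take $t_1<t_2$ from Lemma 8, and put $f_i=w_i(t_i)$. Then
$$\operatorname{tr}f_1\le\nu_{t_2}\le\operatorname{tr}f_2 .$$
By Lemmas 6, 8 and 13, there are a nonzero concentrated $\sigma$ and a potential $\pi$ with $(f_1-f_2)_+\ge P\sigma-\pi$.

We show by induction that $f_1\succeq l\sigma$ for all integers $l\ge0$. If this holds for $l$, then $l\sigma\le\operatorname{tr}f_2$. By Lemma 12, $f_2\ge lP\sigma-\pi'$ for some potential $\pi'$. Where $P\sigma>\pi$, we have $f_1\ge f_2+P\sigma-\pi$. Elsewhere $f_1\ge0\ge(l+1)(P\sigma-\pi)$. In both cases
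$$f_1\ge(l+1)P\sigma-(l+1)\pi-\pi'.$$
Thus $\operatorname{tr}f_1\ge l\sigma$ for every $l$. This contradicts σ-finiteness.

**Proof of Theorem 4(c).**

*Construction.* Let $\mu^i=\mu|_{B_i}$, and let $\nu^i\uparrow\nu$ be finite measures. Take $0\le\vartheta_j\in C_c((0,1/j))$ with integral $1$. For $j>i+1$, solve the equation in $B_j$ with initial datum $\mu^i*\eta_j$ and boundary values
$$(u^i_j)^m(x,t)=\int P(x,\xi)\,\vartheta_j(t-s)\,d\nu^i(\xi,s).$$
Then $u_j^i$ increases with $i$, and
$$P\nu^i_{t-1/j}\le w^i_j(t)\le P\nu^i_t\quad\text{on }\partial B_j.\tag{17}$$

Fix $S<T$. By hypothesis there is a $\lambda$-supersolution $V$ for $\mu$ with $T_\lambda>S$ and $\operatorname{tr}V\ge\nu_S$. By Lemma 12, $P\nu^i_S\le V+\pi^i$ for some potential $\pi^i$.

Let $h^i_j$ be harmonic in $B_j$ with boundary values $\pi^i*\eta_j$. Since $0\le h^i_j\le\pi^i$, we have $h_j^i\to0$ locally uniformly as $j\to\infty$. Lemma 7 gives
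$$w^i_j(t)\le\chi(t)\,V*\eta_j+h^i_j\qquad(t\le S).$$
By Lemma 5 and a diagonal argument, $u^i_j\to u^i$ along a subsequence. Here $u^i$ has trace $\mu^i$, increases with $i$, and satisfies $w^i(t)\le\chi(t)V$. By Lemma 5 again, $u^i$ increases to a solution $u$ on $(0,T)$ with trace $\mu$. Also, (3), (17) and the maximum principle give
$$w^i(t)\le P\nu^i_t+G\mu^i.\tag{18}$$
It remains to prove that $\operatorname{tr}w(t)=\nu_t$.

*No boundary mass is lost.* Let $s<s'<t$. Lemma 6 gives a supersolution in $B_j$ between $w^i_j(s')$ and $w^i_j(t)$, with parameter $\Lambda=p(t-s')^{-q}$. For large $j$ it is at least $P\nu^i_s$ on $\partial B_j$, by (17). By (K) it dominates the $\Lambda$-subsolution $v_{\nu^i_s}$. Hence $w(t)\succeq\nu^i_s$. Letting $i\to\infty$ and $s\uparrow t$ gives $\operatorname{tr}w(t)\ge\nu_t$.

*No boundary mass is created.* Let $\sigma$ be finite and concentrated with $w(t)\succeq\sigma$. Put $\sigma'=\sigma-\sigma\wedge\nu_t$. Since $w\ge w^i$, (18) and (T1) give $(w-w^i)(t)\succeq\sigma'$ for every $i$.

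Fix $S\in(t,T)$ and apply Lemma 6 to $u\ge u^i$ on $[t,S]$. The parameter does not depend on $i$. So (T3) gives
$$(w-w^i)(S)\ge v_{\sigma'}\qquad\text{for every }i .$$
The left side tends to $0$, so $\sigma'=0$. Thus $\operatorname{tr}w(t)\le\nu_t$. ∎

**Example: locally infinite traces.** Let $h_l=a_lP(\cdot,\xi_l)$, and suppose the horoballs $\{h_l>1\}$ are disjoint. Let $\phi(s)=(s-1)_+^{2p}$ for $s\le2$, continued affinely as a $C^1$ function. Since $|\nabla h_l|=nh_l$, we have $\Delta\phi(h_l)\le C\phi(h_l)^q$. Also $\phi(h_l)\ge h_l-\min(h_l,2)$, and $\min(h_l,2)$ is a potential.

So $\sum_l\phi(h_l)$ is a $C$-supersolution whose trace is at least $\sigma=\sum_la_l\delta_{\xi_l}$. By Theorem 4(c), the pair $(0,\sigma\otimes\delta_0)$ comes from a solution. For the Ford horoballs in $\mathbb H^2$, $a_l$ is comparable to the Euclidean diameter, and $\sigma$ is infinite on every arc.

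## 7. Uniqueness for solutions of any sign

**Proposition 14.** Suppose $M$ has a proper $C^2$ function $\Phi\ge1$ with $\Delta\Phi\le C$ and $|\nabla\Phi|^2\le C\Phi$. Let $u_1,u_2$ be very weak solutions of $u_t=\Delta(|u|^{m-1}u)$ on $M\times(0,T)$ with the same initial datum. If $|u_i|\le C\Phi^{1/(m-1)}$, then $u_1=u_2$.

*Proof.* We may take $T<\infty$. Let $D=\int_0^t(|u_1|^{m-1}u_1-|u_2|^{m-1}u_2)\,ds$. Then $\Delta D=u_1-u_2$, so $D\in W^{2,1}_{s,loc}$ for all $s<\infty$. Moreover $|D|\le C\Phi^p$, and $D_t=a\Delta D$ with $0\le a\le C\Phi$.

We have $\Delta\Phi^{p+1}\le C\Phi^p$. So for large $K$, the function $F=D-\epsilon e^{Kt}\Phi^{p+1}$ satisfies $F_t-a\Delta F\le-\epsilon$. It is negative at $t=0$ and outside a compact set.

On a precompact domain $\Delta F$ is bounded, so there $F_t-(a+\delta)\Delta F\le-\epsilon/2$ for small $\delta>0$. The maximum principle for strong solutions of uniformly parabolic equations [Li, Ch. VII] gives $F\le0$. Hence $D\le0$, and by symmetry $D=0$. ∎

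Under the hypotheses of the existence theorem of [GMP3], the function $H$ defined there satisfies $\Delta H(r)\le1$ and $(H')^2\le2H$. So $\Phi=1+H(r)$ is admissible. Uniqueness therefore holds in the whole existence class of [GMP3], with no further assumption.
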